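# Asymptotic optimality in stochastic convex optimization without strict complementarity or constraint qualifications

Claude

*Autonomous unpublished manuscript*

**Abstract.** Duchi and Ruan determined the local asymptotic minimax risk of a stochastic convex program whose solution depends differentiably on a tilt of the objective. We remove the differentiability. Under quadratic growth and twice epi-differentiability, we identify the exact risk, characterize when it is finite, and approach it with one-pass estimators that do not know the distribution. One simple streaming algorithm is within a factor of 2 of the optimal regret on every such problem. For nonlinear programs without strict complementarity it is exactly optimal for regret, with a closed-form constant. In this regime averaged projected SGD can have infinite risk, and sample average approximation can be suboptimal for estimation by an arbitrarily large factor.

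## 1. The problem and previous work

Given i.i.d. samples $S_1,\dots,S_n\sim P$, we wish to minimize
$$F(x)=f(x)+r(x),\qquad f(x)=\mathbb E_P\,\ell(x;S),\qquad x\in\mathbb R^d .$$
Each $\ell(\cdot;s)$ is convex and differentiable, and $f$ is finite. The known function $r$ is proper, closed and convex, with domain $\mathcal X$. It may be the indicator $\delta_{\mathcal X}$ of any closed convex set. Let $x^\star$ be a minimizer and put
$$\xi(s)=\nabla f(x^\star)-\nabla\ell(x^\star;s),\quad \Sigma=\operatorname{Cov}\xi(S),\quad Y_n=n^{-1/2}\sum_{i\le n}\xi(S_i),\quad Z\sim N(0,\Sigma).$$

The best previous results are as follows.

* **Duchi and Ruan** [1, Theorem 1] prove the local minimax lower bound $\mathbb E L(DZ)$, where $D$ is the derivative at $0$ of the solution map $v\mapsto\arg\min(F-\langle v,\cdot\rangle)$. They also give online methods with limit law $DZ$. They assume strict complementarity, second-order sufficiency, and linearly independent or affine active constraints.
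* **Davis, Drusvyatskiy and Jiang** [2] extend the bound to smooth solution maps, including nonconvex problems and variational inequalities. They show that averaged projected SGD attains it when there is a suitably regular active manifold. For nonlinear programs they still assume strict complementarity and linear independence.
* **Khamaru** [3] allows general $r$ and strongly convex $f$. His finite-sample upper bound matches the lower bound of [1] up to constant and logarithmic factors.
* **Yang and Yuan** [4] treat regret for linear objectives, including rates other than $1/n$. They express the exact risk as a supremum of Bayes Jensen gaps, attained by a rule that knows $P$. Their rules that do not know $P$ are shown to attain the rate in general, and the sharp constant at smooth instances.
* **Song, Fang and Ponomarev** [5] study local minimax estimation of a *known* directionally differentiable function of a regular parameter. Our solution map is unknown and may be set-valued.

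## 2. Results

### Assumptions

**(A1)** $\mathbb E|\xi|^2<\infty$, and $\mathbb E|\nabla\ell(x;S)-\nabla\ell(x^\star;S)|^2\le C_0^2|x-x^\star|^2$ for $x\in\mathcal X$.

**(A2)** For some $\mu>0$, $F(x)-F(x^\star)\ge\mu|x-x^\star|^2$ near $x^\star$.

**(A3)** The conjugates $\psi_t=\phi_t^*$ of $\phi_t(w)=t[F(x^\star+w/\sqrt t)-F(x^\star)]$ converge pointwise as $t\to\infty$.

Call the limit $\psi$ and put $\phi=\psi^*$. Then $\psi$ is convex and positively homogeneous of degree 2, with $0\le\psi(h)\le|h|^2/(4\mu)$. Moreover $\partial\psi(h)=\arg\min(\phi-\langle h,\cdot\rangle)$.

Condition (A1) is Assumption D of [1], and (A2) follows from the other assumptions there. Condition (A3) is equivalent to epi-convergence $\phi_t\to\phi$ [6, Theorem 11.34], that is, to twice epi-differentiability. In [1], and in the convex case of [2], $\psi$ is a quadratic form.

Given (A2), condition (A3) is automatic if $\nabla f$ is differentiable at $x^\star$ and $r$ is semialgebraic (Section 3). This covers polynomial, second-order cone and semidefinite constraints with **no constraint qualification**.

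### Risks

Let $\mathcal Q_n(c)=\{Q:\chi^2(Q\|P)\le c^2/n\}$. Normalize $\ell(x^\star;\cdot)=0$, which changes no gradient or regret. Let $F_Q=\mathbb E_Q\ell(\cdot;S)+r$, and let $x_Q$ be any minimizer of $F_Q$. We consider two kinds of loss.

| | loss $\lambda_n(x,Q)$ | limit loss $\lambda(w,h)$ |
|---|---|---|
| regret | $n(F_Q(x)-\min F_Q)$ | $\phi(w)-\langle h,w\rangle+\psi(h)$ |
| estimation, $L\ge0$ | $L(\sqrt n(x-x_Q))$ | $L(w-\nabla\psi(h))$ |

For a possibly randomized sequence of $\mathbb R^d$-valued estimators $\tilde x=(\tilde x_n)$, set
$$\overline R(\tilde x)=\sup_{c,M<\infty}\ \limsup_{n\to\infty}\ \sup_{Q\in\mathcal Q_n(c)}\mathbb E_Q[\lambda_n(\tilde x_n,Q)\wedge M].$$
Define $\underline R$ in the same way with $\liminf$. The truncation strengthens the lower bounds. It makes the upper bounds statements about limit laws, as in [1, 2].

Let $\mathcal H=\operatorname{range}\Sigma$. For a prior $h\sim\pi$ independent of $Z$, define
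$$B(\pi)=\mathbb E\inf_w\mathbb E[\lambda(w,h)\mid h+Z],\qquad V=\sup_\pi B(\pi).$$
The supremum is over finitely supported priors on $\mathcal H$. For estimation losses their atoms must be differentiability points of $\psi$, and $V=0$ if there are none.

**Theorem 1 (exact risk).** Assume (A1)–(A3).

(a) Every $\tilde x$ satisfies $\underline R(\tilde x)\ge V$, for regret and for every $L$ whose truncations $L\wedge M$ are uniformly continuous. The bound already holds over the tilted distributions used in [1].

Suppose further that $\Sigma\succ0$, and that the loss is regret or $L=\|\cdot\|^p$ for any norm and any $p\ge1$.

(b) $V<\infty$ if and only if $\psi$ has a Lipschitz gradient, that is, if and only if the limit problem is tilt stable.

(c) There are one-pass stochastic gradient estimators $\tilde x^{[1]},\tilde x^{[2]},\dots$, not depending on $P$, such that $\lim_j\overline R(\tilde x^{[j]})=V$ for every such $P$.

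### A streaming algorithm

Take any $x_0=x_1\in\mathcal X$ and any $\eta>0$. Set $z_0=0$ and $\eta_k=\eta k^{-2/3}$. Let $I_k=\{(k-1)^4+1,\dots,k^4\}$, and let $I_k'$ consist of its first $k^2$ elements. Iterate
$$
\begin{aligned}
z_k&=z_{k-1}+\sum_{i\in I_k}\nabla\ell(x_k;S_i)+\frac{(k-1)^4}{k^2}\sum_{i\in I_k'}\big[\nabla\ell(x_k;S_i)-\nabla\ell(x_{k-1};S_i)\big],\\
x_{k+1}&=\operatorname{prox}_{\eta_kr}\big(x_k-\eta_kz_k/k^4\big).
\end{aligned}\tag{1}
$$
After $n$ samples, output $\hat x_n=x_{K+1}$, where $K=\lfloor n^{1/4}\rfloor$.

The method uses $n+O(n^{3/4})$ gradients, at most $n^{1/4}$ proximal steps and $O(d)$ memory. It needs no problem constants. It is a batched proximal variant of the recursive estimators STORM and ROOT-SGD [8].

Let $\kappa$ be the essential supremum on $\mathcal H$ of $\operatorname{tr}(\Sigma\nabla^2\psi)$. The derivative is taken in the sense of distributions on $\mathcal H$, so it is a nonnegative measure. We set $\kappa=\infty$ if this measure has no bounded density.

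**Theorem 2 (one algorithm for all geometries).** Assume (A1) and (A2).

(a) $\hat x_n$ minimizes $F-\langle Y_n/\sqrt n,\cdot\rangle$ up to $o_P(1/n)$. Almost surely, $x_k\to x^\star$ and $\operatorname{dist}(0,\partial F(x_k))\to0$.

Assume also (A3).

(b) If $\Sigma\succ0$ or $\psi$ is differentiable, then $\sqrt n(\hat x_n-x^\star)\Rightarrow\nabla\psi(Z)$.

(c) For regret, $\ \kappa/2\le V\le\overline R(\hat x)\le\kappa$.

### Closed forms

Let $r$ be the indicator of $\{x:f_i(x)\le0,\ i\le m\}$, with each $f_i$ convex and $C^2$. Suppose the active constraints are affine or have independent gradients, and that $\nabla f$ is differentiable at $x^\star$. The chain rule [6, Theorem 13.14] gives (A3) with
$$\phi(w)=\tfrac12w^\top Hw+\delta_{\mathcal K}(w).\tag{2}$$
Here $H\succeq0$ is the Hessian of the Lagrangian, and
$$\mathcal K=\{w:\langle\nabla f(x^\star),w\rangle=0,\ \langle\nabla f_i(x^\star),w\rangle\le0\text{ for active }i\}$$
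is the critical cone. Strict complementarity says exactly that $\mathcal K$ is a subspace.

**Theorem 3 (no strict complementarity).** Assume (A1)–(A3), and (2) for some $H\succeq0$ and closed convex cone $\mathcal K$. Suppose that $\Sigma\succ0$ or that $\mathcal K$ is a subspace. Let $\Pi$ be the orthogonal projector onto $\mathcal T=\operatorname{span}\mathcal K$.

If $H$ is not positive definite on $\mathcal T$, then $V=\infty$ for regret and for $\|\cdot\|^p$. Otherwise, put $D=(\Pi H\Pi)^\dagger$. Then:

(a) $\underline R(\tilde x)\ge\mathbb EL(DZ)$ for every $\tilde x$ and every lower semicontinuous, symmetric, quasiconvex $L\ge0$.

(b) In each case below, $\overline R(\hat x)=\inf_{\tilde x}\underline R(\tilde x)$ equals the stated value.

| cone $\mathcal K$ | loss | optimal risk |
|---|---|---|
| any | regret | $\frac12\operatorname{tr}(D\Sigma)$ |
| any | $g(w^\top Hw)$, with $g\ge0$ continuous and nondecreasing | $\mathbb E\,g(Z^\top DZ)$ |
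| half-space of $\mathcal T$ | $w^\top Aw$, with $A\succeq0$ | $\max\{\operatorname{tr}(AD\Sigma D),\operatorname{tr}(AD_0\Sigma D_0)\}$ |
| subspace | any continuous $L$ as in (a) | $\mathbb EL(DZ)$ |

Here $D_0$ is defined like $D$, with the boundary of the half-space in place of $\mathcal T$.

The subspace case recovers Theorem 1 of [1], without its Assumption E on sample Hessians. (The matrix printed there as $\Pi H^\dagger\Pi$ should be read as $(\Pi H\Pi)^\dagger$, as in [2].) Under linear independence, $\mathcal T$ is the tangent space to the constraints with positive multipliers. So for $\Sigma\succ0$ the risk is finite exactly when the strong second-order sufficient condition holds.

The standard methods do not retain their optimality in this regime.

**Proposition 4.** Let $\ell(x;s)=\frac12|x-s|^2$, $P=N(0,I_d)$ and $r=\delta_{\mathbb R^d_+}$.

(a) For $d=1$ and squared error, the optimal risk is $1$. Averaged projected SGD with steps $k^{-\beta}$, $\frac12<\beta<1$, started at $0$, has $\underline R=\infty$.

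(b) For $L(w)=|w|^2+(\sum_iw_i)^2$, sample average approximation has $\underline R\ge d^2/(2\pi)$, whereas $V=O(d^2/\log d)$.

**Scope.** All results are asymptotic and concern convex problems. The estimators of Theorem 1(c) reach $V$ only in the limit $j\to\infty$, and their cost per sample grows rapidly with $j$ and $d$. We do not claim that the factor 2 in Theorem 2(c) is best possible.

## 3. Localization

**Lemma 5.** Assume (A2) and (A3). Let $h_n\to h$ and $\epsilon_n\to0$. Let $g_n$ be closed convex functions with the same domains as $\phi_n$, on which
$$|g_n(w)-\phi_n(w)+\langle h_n,w\rangle|\le\epsilon_n|w|^2 .$$

(i) For some $\rho$ and all large $n$, $g_n(w)\ge|w|$ whenever $|w|\ge\rho$. This part does not need (A3).

(ii) $\min g_n\to-\psi(h)$.

(iii) If $g_n(w_n)-\min g_n\to0$, then $(w_n)$ is bounded and its cluster points lie in $\partial\psi(h)$.

*Proof.* On $|w|=\rho$ we have $g_n\ge(\mu-\epsilon_n)\rho^2-|h_n|\rho\ge\rho$, provided first $\rho$ and then $n$ are large. Convexity and $g_n(0)=0$ give (i).

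The same bound applies to $\phi_n-\langle h,\cdot\rangle$, whose minimum is $-\psi_n(h)$. This function differs from $g_n$ by $o(1)$ on the ball of radius $\rho$, which gives (ii).

For (iii), boundedness follows from (i). For any $y$,
$$\psi_n(y)\ge\langle y,w_n\rangle-\phi_n(w_n)=\psi(h)+\langle y-h,w_n\rangle+o(1).$$
Now pass to the limit. ∎

Part (i) also justifies the semialgebraic claim in Section 2. Restrict the supremum defining $\psi_t(h)$ to a fixed large ball, and replace $f$ by its second-order Taylor polynomial. This changes $\psi_t(h)$ by $o(1)$. The result is a bounded semialgebraic function of $t$, so it converges.

For $Q\in\mathcal Q_n(c)$, put $h_Q=\sqrt n\,\mathbb E_Q\xi\in\mathcal H$. These vectors are bounded, by Cauchy–Schwarz. To bound $\overline R$, it therefore suffices to consider subsequences $Q_n\in\mathcal Q_n(c)$ with $h_{Q_n}\to h$. We call these *local sequences with limit $h$*.

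**Lemma 6.** Along a local sequence with limit $h$:

(i) The functions $g_n(w)=n[F_{Q_n}(x^\star+w/\sqrt n)-F_{Q_n}(x^\star)]$ satisfy the hypotheses of Lemma 5.

(ii) $Q_n^n$ is contiguous to $P^n$, and $Y_n\Rightarrow h+Z$ under $Q_n^n$.

*Proof.* By convexity,
$$0\le\ell(x;s)-\langle\nabla\ell(x^\star;s),x-x^\star\rangle\le\langle\nabla\ell(x;s)-\nabla\ell(x^\star;s),x-x^\star\rangle .$$
For $x\in\mathcal X$, the middle term thus has $L^2(P)$ norm at most $C_0|x-x^\star|^2$. Cauchy–Schwarz gives (i) with $h_n=h_{Q_n}$ and $\epsilon_n=cC_0/\sqrt n$. Closedness follows from Fatou's lemma.

Contiguity follows from $\mathbb E_P(dQ_n^n/dP^n)^2\le e^{c^2}$. Finally, $\sqrt n(e^{i\langle t,\xi\rangle/\sqrt n}-1)\to i\langle t,\xi\rangle$ in $L^2(P)$. Hence
$$\mathbb E_{Q_n}e^{i\langle t,\xi\rangle/\sqrt n}=1+\frac{i\langle t,h\rangle-\frac12t^\top\Sigma t}{n}+o(1/n),$$
which gives the limit law. ∎

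## 4. Proof of Theorem 1(a)

As in [1], let $dP_u\propto(1+\tau(\langle u,\xi\rangle))\,dP$. Here $\tau:\mathbb R\to[-1,1]$ is smooth, Lipschitz and equal to the identity near $0$.

Fix an admissible finite prior $\pi$. For each atom $h$, let $Q_{n,h}=P_{\Sigma^\dagger h/\sqrt n}$. Dominated convergence gives
$$\sqrt n\,(dQ_{n,h}/dP-1)\to\langle\Sigma^\dagger h,\xi\rangle\quad\text{in }L^2(P).$$
So $Q_{n,h}$ is a local sequence with limit $h$, for $c$ large. Local asymptotic normality [7, Lemma 25.14] gives
$$\mathcal L_{n,h}:=\frac{dQ_{n,h}^n}{dP^n}=\exp\big(\langle\Sigma^\dagger h,Y_n\rangle-\tfrac12h^\top\Sigma^\dagger h+o_P(1)\big).$$
Under $P$, these ratios converge jointly in law to the likelihood ratios $\mathcal L_h$ of $N(h,\Sigma)$ to $N(0,\Sigma)$, evaluated at $Z$.

For nonnegative weights $q=(q_h)$, define
$$b_n(q)=\inf_x\sum_hq_h\big(\lambda_n(x,Q_{n,h})\wedge M\big),\qquad b(q)=\inf_w\sum_hq_h\big(\lambda(w,h)\wedge M\big).$$
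Both are $M$-Lipschitz in the $\ell^1$ norm. We claim that $\liminf_n b_n(q)\ge b(q)$.

For estimation losses, Lemmas 5 and 6 give $\sqrt n(x_{Q_{n,h}}-x^\star)\to\nabla\psi(h)$. The claim then follows from uniform continuity.

For regret, take near-minimizers $x^\star+w_n/\sqrt n$ and pass to a subsequence. If $|w_n|\to\infty$, every loss tends to infinity by Lemma 5(i). If $w_n\to w$, Fenchel's inequality gives $\liminf\phi_n(w_n)\ge\phi(w)$. Each loss then has lower limit at least $\lambda(w,h)$, by Lemma 5(ii). This proves the claim.

The maximal truncated risk of any estimator is at least $\mathbb E_P\,b_n((\pi_h\mathcal L_{n,h})_h)$. By Skorokhod representation and Fatou's lemma, its lower limit is at least $\mathbb E\,b((\pi_h\mathcal L_h)_h)$.

Finally,
$$\sum_h q_h(\lambda\wedge M)\ge\min\Big\{\sum_h q_h\lambda,\ M\min_hq_h\Big\},$$
and all the weights $\pi_h\mathcal L_h$ are positive. So the last expectation increases to $B(\pi)$ as $M\to\infty$. ∎

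## 5. Analysis of the algorithm

Section 7 needs a tilted version of (1). For a horizon $n$ and $u\in\mathbb R^d$, replace $z_k/k^4$ by $z_k/k^4-u/\sqrt n$ in the proximal step. Call the output $\hat x_n^u$.

**Lemma 7.** Under (A1) and (A2), $\hat x_n^u$ minimizes $G=F-\langle (Y_n+u)/\sqrt n,\cdot\rangle$ up to $o_P(1/n)$, uniformly for $u$ in bounded sets.

*Proof.* Constants below do not depend on $n$, on $k\le K$, or on $u$ in a given bounded set. Write $\xi_i=\xi(S_i)$, $d_k=|x_k-x^\star|$, and
$$\zeta_i(x)=\nabla\ell(x;S_i)-\nabla f(x)+\xi_i .$$
The vector $\zeta_i(x)$ is centered, with second moment at most $C_0^2|x-x^\star|^2$. Telescoping (1) shows that the gradient error is
$$e_k:=\frac{z_k}{k^4}-\frac u{\sqrt n}-\nabla f(x_k)=-\frac1{k^4}\sum_{i\le k^4}\xi_i-\frac u{\sqrt n}+\frac{\Gamma_k}{k^4},\tag{3}$$
where $\Gamma_0=0$ and
$$\Gamma_k-\Gamma_{k-1}=\sum_{i\in I_k}\zeta_i(x_k)+\frac{(k-1)^4}{k^2}\sum_{i\in I_k'}[\zeta_i(x_k)-\zeta_i(x_{k-1})].$$
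Thus $\Gamma_k$ is a martingale for $\mathcal F_k=\sigma(S_i:i\le k^4)$, and
$$\mathbb E\big[|\Gamma_k-\Gamma_{k-1}|^2\mid\mathcal F_{k-1}\big]\le Ck^6(d_k^2+d_{k-1}^2).\tag{4}$$

*Step 1: boundedness.* The proximal map is nonexpansive, $\nabla f$ is monotone, and $|\nabla f(x_k)-\nabla f(x^\star)|\le C_0d_k$. Hence
$$d_{k+1}\le(1+C\eta_k^2)d_k+\eta_k|e_k|.\tag{5}$$
Let $m_k=\max_{i\le k}\|d_i\|_{L^2}$. By (3) and (4), $\|e_k\|_{L^2}\le C(k^{-2}+k^{-1/2}m_k)$.

Both $\sum\eta_k^2$ and $\sum\eta_kk^{-1/2}$ are finite, so (5) gives $m_k\le C$. It follows that $\mathbb E\sum\eta_k|e_k|\le C$, and then (5) gives $\mathbb E\max_kd_k\le C$.

The events $\Omega_k=\{\max_{i\le k}d_i\le\rho\}\in\mathcal F_{k-1}$ therefore have probability at least $1-C/\rho$. Fix $\rho$, and let constants depend on it from now on. By (A2) and convexity, $F-F(x^\star)\ge c|\cdot-x^\star|^2$ on the ball of radius $\rho$ about $x^\star$.

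*Step 2: the rate.* Optimality of the proximal step means that
$$(x_k-x_{k+1})/\eta_k-\nabla f(x_k)-e_k\in\partial r(x_{k+1}).\tag{6}$$
For $y\in\mathcal X$, convexity gives
$$f(x_{k+1})-f(y)\le\langle\nabla f(x_k),x_{k+1}-y\rangle+\langle\nabla f(x_{k+1})-\nabla f(x_k),x_{k+1}-x_k\rangle .$$
Add the subgradient inequality from (6). The three-point identity and Young's inequality then give
$$
\begin{aligned}
&\eta_k\big[F(x_{k+1})-F(y)+\langle e_k,x_{k+1}-y\rangle\big]\\
&\qquad\le\tfrac12|x_k-y|^2-\tfrac12|x_{k+1}-y|^2+\tfrac12C_0^2\eta_k^2(d_k+d_{k+1})^2 .
\end{aligned}\tag{7}
$$
Take $y=x^\star$. For $k$ beyond a constant, on $\Omega_{k+1}$,
$$d_{k+1}^2\le(1-c\eta_k)d_k^2+C\eta_k|e_k|^2.\tag{8}$$

Put $A_k=\max_{i\le k}i^4\,\mathbb E[d_i^2;\Omega_i]$. The martingale $\sum_{i\le k}1_{\Omega_i}(\Gamma_i-\Gamma_{i-1})$ equals $\Gamma_k$ on $\Omega_k$. By (4), its second moment is at most $Ck^3A_k$. Hence
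$$k^4\,\mathbb E[|e_k|^2;\Omega_k]\le C(1+A_k/k).$$
Since $k\eta_k\to\infty$, (8) gives, for large $k$,
$$(k+1)^4\,\mathbb E[d_{k+1}^2;\Omega_{k+1}]\le(1-c\eta_k/2)A_k+C\eta_k .$$
Thus $A_k\le C$. As $\rho$ is arbitrary, $d_k=O_P(k^{-2})$. Doob's inequality also gives $\max_{k\le K}|\Gamma_k|=O_P(K^{3/2})$.

*Step 3: the final window.* Let $J=K-\lceil K^{5/6}\rceil$ and $v=(Y_n+u)/\sqrt n$. Kolmogorov's inequality gives
$$\max_{J\le k\le K}\Big|\sum_{k^4<i\le n}\xi_i\Big|=O_P(K^{23/12}).$$
Also $|k^{-4}-n^{-1}|=O(K^{-4-1/6})$ in this range. So (3) yields
$$\max_{J\le k\le K}|e_k+v|=O_P(K^{-2-1/12}).$$

By (8), $d_{k+1}^2\le\max\{d_k^2,C|e_k|^2\}$ on $\Omega_{k+1}$. Hence $\max_{J\le k\le K+1}d_k=O_P(K^{-2})$. By (A2), with probability tending to one, $G$ has a minimizer $y^\star$ with $|y^\star-x^\star|\le|v|/\mu=O_P(K^{-2})$.

Consequently (7) gives a single $\delta=O_P(K^{-4-1/12})$ such that
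$$\eta_k[G(x_{k+1})-G(y)]\le\tfrac12|x_k-y|^2-\tfrac12|x_{k+1}-y|^2+\eta_k\delta\tag{9}$$
for all $J\le k\le K$ and all $y\in\{y^\star,x_J,\dots,x_K\}$.

*Step 4: the last iterate.* We use the suffix-averaging argument of Shamir and Zhang [9]. Put
$$T_j=\sum_{k=j}^K\eta_k,\qquad \bar G_j=T_j^{-1}\sum_{k=j}^K\eta_kG(x_{k+1}).$$
Summing (9) with $y=y^\star$, and using $T_J\ge cK^{1/6}$, gives
$$\bar G_J\le\min G+O_P(K^{-4-1/6})+\delta .$$
Summing (9) over $k\ge j+1$ with $y=x_{j+1}$ gives $\bar G_{j+1}\le G(x_{j+1})+\delta$. Since $T_j\bar G_j=\eta_jG(x_{j+1})+T_{j+1}\bar G_{j+1}$, it follows that
$$\bar G_{j+1}\le\bar G_j+\delta\eta_j/T_j .$$
Finally $\sum_{j=J}^K\eta_j/T_j=O(\log K)$. Therefore
$$G(x_{K+1})-\min G=\bar G_K-\min G=O_P(K^{-4-1/12}\log K)=o_P(1/n).\qquad∎$$

**Proof of Theorem 2(a) and (b).** The first claim of (a) is Lemma 7 with $u=0$. In that case the iterates do not depend on $n$, and Step 2 gives
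$$\sum_k\mathbb E\big[d_k^2/\eta_k^2+|e_k|^2;\Omega_k\big]<\infty .$$
Letting $\rho\to\infty$ shows that $d_k/\eta_k\to0$ and $e_k\to0$ almost surely. Adding $\nabla f(x_{k+1})$ to (6) completes (a).

Now assume (A3), and take a local sequence with limit $h$. By contiguity, Lemma 7 remains true under $Q_n$. Apply Lemmas 5 and 6 with Skorokhod representation. The triple consisting of $Y_n$, $\sqrt n(\hat x_n^u-x^\star)$ and the regret of $\hat x_n^u$ is tight, and every weak limit has the form
$$\big(h+Z,\ W,\ \phi(W)-\langle h,W\rangle+\psi(h)\big),\qquad W\in\partial\psi(h+Z+u).\tag{10}$$
For the last coordinate, near-optimality forces $\phi_n(\sqrt n(\hat x_n^u-x^\star))$ to converge to
$$\langle h+Z+u,W\rangle-\psi(h+Z+u)=\phi(W).$$

A finite convex function is differentiable almost everywhere. So (10) with $Q_n=P$ and $u=0$ proves (b). ∎

We record a further consequence of (10). If $\psi$ is differentiable, then for regret and for continuous $L$,
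$$\overline R(\hat x)\le\sup_{h\in\mathcal H}\mathbb E\,\lambda(\nabla\psi(h+Z),h).\tag{11}$$

## 6. The regret constant and finiteness

**Proof of Theorem 2(c).** For $a\in\mathcal H$, let $\Psi_a(t)=\mathbb E\psi(a+\sqrt tZ)$. By the heat equation on $\mathcal H$, $2\Psi_a'(t)$ is the convolution of $\operatorname{tr}(\Sigma\nabla^2\psi)$ with $N(0,t\Sigma)$, evaluated at $a$.

Homogeneity gives $\Psi_a'(t)=\Psi'_{a/\sqrt t}(1)$. So the supremum of this convolution does not depend on $t$. Letting $t\downarrow0$ gives
$$\kappa=\sup_{a\in\mathcal H}2\Psi_a'(1).$$

*Upper bound.* For $u=0$, the limiting regret in (10) equals
$$\psi(h)-\psi(h+Z)+\langle Z,W\rangle .$$
The restriction of $\psi$ to $\mathcal H$ is differentiable almost everywhere, so $\mathbb E\langle Z,W\rangle=2\Psi_h'(1)\le\kappa$. Jensen's inequality gives $\psi(h)\le\mathbb E\psi(h+Z)$. Thus $\overline R(\hat x)\le\kappa$.

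*Lower bound.* Since $\phi^*=\psi$, the Bayes risk is a Jensen gap, as in [4]:
$$B(\pi)=\mathbb E\psi(h)-\mathbb E\psi\big(\mathbb E[h\mid h+Z]\big).$$

The inequality $B(\pi)\le V$ extends to Gaussian priors on $\mathcal H$. To see this, take finitely valued $h_i\to h$ in $L^2$. By Bayes' formula the posterior-mean functions converge locally uniformly, so the posterior means converge in probability. Their squares are uniformly integrable by conditional Jensen, and $0\le\psi\le C|\cdot|^2$. So the Bayes risks converge.

Take $\pi=N(\sqrt t\,a,t\Sigma)$. The posterior mean has law $N(\sqrt t\,a,\frac{t^2}{1+t}\Sigma)$. By homogeneity,
$$V\ge t\Big[\Psi_a(1)-\Psi_a\Big(\frac t{1+t}\Big)\Big]\longrightarrow\Psi_a'(1)\qquad(t\to\infty).$$
Hence $V\ge\kappa/2$. The middle inequality is Theorem 1(a). ∎

**Proof of Theorem 1(b).** The distributional Hessian of $\psi$ is positive semidefinite, and $\Sigma\succ0$. So $\kappa<\infty$ exactly when this Hessian is bounded. This settles regret.

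For $\|\cdot\|^p$, a Lipschitz gradient gives $V<\infty$ by (11).

Conversely, take differentiability points $h,h'$ with $|h-h'|=1$. The laws $N(h,\Sigma)$ and $N(h',\Sigma)$ have overlap bounded away from zero. The uniform prior on $\{h,h'\}$ therefore gives
$$V\ge c\|\nabla\psi(h)-\nabla\psi(h')\|^p .$$
If $V<\infty$, homogeneity shows that $\nabla\psi$ is Lipschitz on its domain, which has full measure. Since $\partial\psi$ is the convex hull of limits of gradients, $\psi$ is differentiable everywhere with Lipschitz gradient. ∎

## 7. Proof of Theorem 1(c)

The estimator uses tilted runs of (1) to learn the local solution map, and then solves a finite decision problem.

Fix $j$. Put $\nu=1+1/j$ and $\Theta=2^{-j}\mathbb Z^d\cap[-j,j]^d$, and write $[\cdot]$ for rounding to $\Theta$. For regret, set $p=2$ and $\mathcal A=\Theta$. For $\|\cdot\|^p$, set $\mathcal A=2^{-j}\mathbb Z^d\cap[-j^2,j^2]^d$.

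**A finite game.** Given $\Lambda\in\mathbb R^{\mathcal A\times\Theta}$, one observes $U\sim N(\theta,\nu I)$ with $\theta\in\Theta$, chooses $a\in\mathcal A$, and loses $\Lambda(a,\theta)$. By the minimax theorem, the value $\operatorname{val}(\Lambda)$ over randomized rules is the largest Bayes risk.

There is a rule $q(a\mid\Lambda,U)$, jointly continuous in $(\Lambda,U)$, whose maximal risk is at most $\operatorname{val}(\Lambda)+2^{-j}$ for every $\Lambda$. To construct it, first fix $\Lambda$ and mollify a nearly minimax rule in $U$. This rule stays nearly minimax in a neighborhood of $\Lambda$, because risks and values are 1-Lipschitz in the maximum norm. Risk is linear in the rule, so a partition of unity in $\Lambda$ combines these local rules.

**The estimator.**

1. Run (1) on the first $\lfloor\sqrt n\rfloor$ samples. Let $\hat\Sigma$ be the sample covariance of the gradients at its output, over the next $\lfloor\sqrt n\rfloor$ samples. By (A1) and Theorem 2(a), $\hat\Sigma\to\Sigma$ in probability.

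2. Draw $\gamma\sim N(0,I)$. On the remaining samples, run the tilted algorithm in parallel for each $\theta\in\Theta$, with $u=\hat\Sigma^{1/2}(\sqrt j\,\gamma+\theta)$. Call the outputs $y_\theta$.

3. For regret, action $a$ outputs $y_a$, and we set
$$\hat\Lambda(a,\theta)=\sqrt n\int_0^1\big\langle y_{[a+t(\theta-a)]}-y_a,\ \hat\Sigma^{1/2}(\theta-a)\big\rangle\,dt .$$
For $\|\cdot\|^p$, action $a$ outputs $y_0+a/\sqrt n$, and we set $\hat\Lambda(a,\theta)=\|a-\sqrt n(y_\theta-y_0)\|^p$.

4. Put $U=-(\sqrt j+1/\sqrt j)\gamma$, and draw the action from $q(\cdot\mid\hat\Lambda,U)$.

**Its limit.** If $V=\infty$, part (a) already proves the claim. By part (b), we may therefore assume that $\sigma(\theta)=\nabla\psi(\Sigma^{1/2}\theta)$ is Lipschitz.

Take a local sequence with limit $\Sigma^{1/2}\theta_0$. Then $\Sigma^{-1/2}Y_n\Rightarrow X\sim N(\theta_0,I)$. We use the standard Gaussian splitting (see [10]):
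$$X_1=X+\sqrt j\,\gamma,\qquad X_2=X-\gamma/\sqrt j .$$
These are independent, and $U=X_2-X_1$. With $\vartheta=\theta_0-X_1$, we get
$$\vartheta\sim N(0,(1+j)I),\qquad U\mid X_1\sim N(\vartheta,\nu I).$$

The tilts are independent of the remaining samples, and Lemma 7 is uniform in $u$. So (10) applies jointly to the finitely many runs, and
$$\sqrt n(y_\theta-x^\star)\Rightarrow\sigma(X_1+\theta).$$
The rescaled output of action $a$ converges to $w_a=\sigma(X_1+a)$ for regret, and to $w_a=\sigma(X_1)+a$ otherwise. For all $\theta\in\mathbb R^d$, define
$$\Lambda(a,\theta)=\lambda\big(w_a,\Sigma^{1/2}(X_1+\theta)\big).$$
The limiting loss of action $a$ is $\Lambda(a,\vartheta)$. For regret,
$$\Lambda(a,\theta)=\int_0^1\big\langle\sigma(X_1+a+t(\theta-a))-\sigma(X_1+a),\ \Sigma^{1/2}(\theta-a)\big\rangle\,dt .$$

Write $\varepsilon_j$ for any bound of the form $Cj^C2^{-j}$, with $C$ independent of $j$, $\theta_0$ and $X_1$. Since $\sigma$ is Lipschitz, the following hold for both losses.

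* $\hat\Lambda$ converges, jointly with the variables above, to a matrix $\Lambda'$ that depends only on $X_1$. It is within $\varepsilon_j$ of $\Lambda$ on $\mathcal A\times\Theta$.
* $0\le\Lambda(a,\theta)\le C(j^2+|\theta|)^p$.
* $|\Lambda(a,\theta)-\Lambda(a,[\theta])|\le\varepsilon_j$ for $\theta\in[-j,j]^d$.

By continuity of $q$, the limiting truncated risk is at most
$$\mathbb E\sum_aq(a\mid\Lambda',U)\,\Lambda(a,\vartheta).\tag{12}$$

**The value of the finite game.** Fix $X_1$ and a prior on $\Theta$, and first allow all actions $w\in\mathbb R^d$. This is the problem defining $V$, with a translated finite prior and noise variance multiplied by $\nu$. Since $\lambda(tw,th)=t^p\lambda(w,h)$, its Bayes risk is at most $\nu^{p/2}V$.

For regret, a Bayes action is $\sigma(X_1+\bar\theta)$, where $\bar\theta\in[-j,j]^d$ is the posterior mean. For $\|\cdot\|^p$, all targets lie within $Cj$ of $\sigma(X_1)$, and hence so does a Bayes action. In both cases, for large $j$, rounding to $\mathcal A$ costs at most $\varepsilon_j$. Therefore
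$$\operatorname{val}(\Lambda')\le\nu^{p/2}V+\varepsilon_j .$$

**Conclusion.** Condition on $X_1$ in (12). If $\vartheta\in[-j,j]^d$, replace $\vartheta$ by $[\vartheta]$. This changes the law of $U$ by $O(2^{-j})$ in total variation, and the losses by at most $\varepsilon_j$. So the conditional risk is at most $\nu^{p/2}V+\varepsilon_j$.

The complementary event has probability at most $2de^{-j/4}$. By Cauchy–Schwarz it contributes at most $Cj^{2p}e^{-j/8}$. These bounds are uniform in $\theta_0$, so
$$V\le\overline R(\tilde x^{[j]})\le(1+1/j)^{p/2}V+\varepsilon_j+Cj^{2p}e^{-j/8}.\qquad∎$$

## 8. Closed forms and examples

**Lemma 8.** Suppose $\psi$ is differentiable and $\nabla\psi$ has Jacobian $D$ at some $a\in\mathcal H$. Then $\underline R(\tilde x)\ge\mathbb EL(DZ)$ for every $\tilde x$ and every lower semicontinuous, symmetric, quasiconvex $L\ge0$.

*Proof.* The bounded Lipschitz losses
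$$L_m(w)=\int_0^m\min\{1,\ m\operatorname{dist}(w,\{L\le s\})\}\,ds$$
increase to $L$. Each is a mixture of symmetric quasiconvex functions. By Theorem 1(a), it suffices to show $V\ge\mathbb EL_m(DZ)$ for the loss $L_m$.

Translate a finite prior by $ta$. By homogeneity,
$$\nabla\psi(ta+h)-t\nabla\psi(a)\to Dh\qquad(t\to\infty).$$
So $V$ is at least the Bayes risk of any finite prior for estimating $Dh$.

That Bayes risk is weakly continuous in the prior, because all risk functions are uniformly bounded and uniformly Lipschitz on $\mathcal H$. The bound therefore extends to the prior $N(0,t\Sigma)$. By Anderson's lemma [7, Lemma 8.5], its Bayes risk is $\mathbb EL_m(\sqrt{t/(1+t)}\,DZ)$. Let $t\to\infty$. ∎

**Proof of Theorem 3.** Suppose $Hv=0$ for some nonzero $v\in\mathcal T$. By (A2), $\mathcal K$ is then not a subspace, so $\Sigma\succ0$. Take $w\in\operatorname{ri}\mathcal K$. For small $\epsilon$, both $w$ and $w+\epsilon v$ lie in $\partial\psi(Hw)$. Theorem 1(b) gives $V=\infty$.

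Otherwise $|w|_H=(w^\top Hw)^{1/2}$ is a Euclidean norm on $\mathcal T$, and $\langle h,w\rangle=\langle Dh,w\rangle_H$ for $w\in\mathcal T$. So $\nabla\psi(h)$ is the projection of $Dh$ onto $\mathcal K$ in this norm. In particular,
$$|\nabla\psi(h+z)-\nabla\psi(h)|_H^2\le|Dz|_H^2=z^\top Dz.\tag{13}$$
On the nonempty open set $\{h:Dh\in\operatorname{ri}\mathcal K\}$ we have $\nabla\psi(h)=Dh$. This set meets $\mathcal H$ under either hypothesis of the theorem. Lemma 8 now gives (a). We also get $\kappa\ge\operatorname{tr}(D\Sigma)$.

*First row.* Theorem 2(c) gives the lower bound. By (13), the regret in (11) satisfies
$$\lambda(\nabla\psi(h+Z),h)=\int_0^1\langle Z,\nabla\psi(h+Z)-\nabla\psi(h+tZ)\rangle\,dt\le\tfrac12Z^\top DZ .$$

*Second and fourth rows.* The lower bounds are (a). The upper bounds follow from (11), using (13) for the second row and $\nabla\psi(h)=Dh$ for the fourth.

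*Third row.* Let $b\in\mathcal K$ be the $H$-unit vector that is $H$-orthogonal to the boundary of $\mathcal K$ in $\mathcal T$. Then
$$\nabla\psi(h)=D_0h+b\langle b,h\rangle_+,\qquad D=D_0+bb^\top .$$
Both $D_0$ and $D$ occur as Jacobians, so Lemma 8 gives the lower bound.

For the upper bound, put
$$\Delta=\langle b,h+Z\rangle_+-\langle b,h\rangle_+,\qquad q=\mathbb P(\langle b,h+Z\rangle>0).$$
We have $\Delta^2\le\langle b,Z\rangle\Delta$, and Gaussian integration by parts gives $\mathbb E[Z\Delta]=q\Sigma b$. Expanding the square,
$$\mathbb E|D_0Z+b\Delta|_A^2\le(1-q)\,\mathbb E|D_0Z|_A^2+q\,\mathbb E|DZ|_A^2 .$$
Now apply (11). ∎

**Proof of Proposition 4.** Here $x^\star=0$, $\Sigma=H=I$ and $\nabla\psi(h)=h_+$.

(a) Theorem 3 gives the optimal risk $1$. With $\alpha_k=k^{-\beta}$, projected SGD is
$$x_{k+1}=\big((1-\alpha_k)x_k+\alpha_kS_k\big)_+ .$$
Let $y_k$ follow the same recursion without the positive part. By induction, $x_k\ge(y_k)_+$. For $k\ge2$, $y_k$ is a centered Gaussian with variance of order $\alpha_k$.

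Hence $U_n=n^{-1}\sum_{k\le n}(y_k)_+$ has mean of order $n^{-\beta/2}$. Minkowski's inequality gives $\|U_n\|_{L^2}\le\sqrt\pi\,\mathbb EU_n$. By the Paley–Zygmund inequality, the averaged iterate exceeds $cn^{-\beta/2}$ with probability at least $1/(4\pi)$. Since $\beta<1$, its truncated risk has lower limit at least $M/(4\pi)$ for every $M$.

(b) Under $P$, the rescaled sample average approximation has law $Z_+$. Its risk is at least $(\sum_i\mathbb E(Z_i)_+)^2=d^2/(2\pi)$.

To bound $V$, we use the bias-reduction idea of [11]. Start from
$$t_+=\frac t2+\frac1\pi\int_0^\infty\frac{1-\cos\omega t}{\omega^2}\,d\omega ,$$
and define
$$g(y)=\frac y2+\frac1\pi\int_0^T\frac{1-e^{\omega^2/2}\cos\omega y}{\omega^2}\,d\omega .$$
Since $\mathbb E\cos\omega(t+Z_1)=e^{-\omega^2/2}\cos\omega t$, the bias of $g(t+Z_1)$ for $t_+$ is at most $2/(\pi T)$, for every $t$.

The second mean value theorem and boundedness of the sine integral give $|g'|\le Ce^{T^2/2}$. So the variance is at most $Ce^{T^2}$.

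Apply $g$ to each coordinate, with $T^2=\frac12\log d$. The resulting rule has risk $O(d^2/\log d+d^{3/2})$, uniformly in $h$. This bounds every Bayes risk, and hence $V$. ∎
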